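\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\js}{\langle s\rangle}

\title{Diffusion limit for comets in the three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the spatial three-body problem formed by a star, a planet of mass $\mu$, and a comet of mass $O(\mu)$ on a nearly parabolic orbit with binding energy $\delta$. Since the work of van Woerkom and Oort, the energy of such a comet has been modeled by a diffusion. We derive this model from Newton's equations. With only the initial phase of the planet chosen at random, we prove that as $\mu\to0$ the rescaled energy converges to Brownian motion, the comet is ejected with probability tending to one, and its lifetime follows the law of Hammersley and Yabushita. The results hold for almost every pair of disjoint orbits when $\mu\ll\delta\ll\mu^\theta$, where $\theta<1$ is explicit and equals $2/3$ in the nondegenerate case. The proof uses standard pairs for the return map to perihelion.
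\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{A comet in the three-body problem}

Fix $\alpha\ge0$. A star, a planet and a comet have masses $1-\mu$, $\mu$, $\alpha\mu$ and positions $x_0,x_1,x_2\in\R^3$. The case $\alpha=0$ is the restricted problem. Put $\nu=(1+\alpha\mu)^{1/3}$ and $\beta=\alpha/((1-\mu)\nu)$. In the Jacobi vectors $b=x_1-x_0$ and $q=\nu^{-1}(x_2-(1-\mu)x_0-\mu x_1)$, Newton's equations read
\begin{equation}\label{newton}
\ddot q=-\frac q{|q|^3}+\mu\nabla_qV_\mu,\qquad
\ddot b=-\frac b{|b|^3}+\mu\beta\nabla_bV_\mu,
\end{equation}
where
\[
\frac1{|q|}+\mu V_\mu(q,b)=\frac{1-\mu}{|q+\mu b/\nu|}+\frac{\mu}{|q-(1-\mu)b/\nu|}.
\]
In particular $V_0=|q-b|^{-1}-|q|^{-1}-q\cdot b\,|q|^{-3}$. The \emph{binding energy} of the comet and the Keplerian energy of the planet are
\[
e=\frac1{|q|}-\frac{|\dot q|^2}2,\qquad h=\frac{|\dot b|^2}2-\frac1{|b|}.
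\]
An ellipse with binding energy $e>0$ has period $P(e)=2\pi(2e)^{-3/2}$. We use the scaling symmetry to normalize the energy integral:
\begin{equation}\label{energy}
h-\beta(e+\mu V_\mu)=-\tfrac12 .
\end{equation}

The two osculating conics are determined by $e$, $h$ and their \emph{shape} $y$. By this we mean the perihelion distance $p>0$ of the comet, the directions $\mathbf n_1,\mathbf n_2$ of its position and velocity at perihelion, and the oriented ellipse of the planet rescaled to semimajor axis $1$. Shapes form a connected analytic manifold of dimension $8$.

A shape defines a parabolic Kepler motion $Q(s)$, with perihelion at $s=0$, and a $2\pi$-periodic Kepler motion $b(\lambda)$. Here $\lambda$ is the mean longitude, whose origin we choose locally analytically in $y$. We call $y$ \emph{admissible} if this parabola and this ellipse are disjoint. To first order, a perihelion passage at $\lambda=\tau$ then changes $e$ by $\mu f(\tau)$, where
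\begin{equation}\label{kick}
f(\tau)=-\int_\R \dot Q(s)\cdot\nabla_qV_0\big(Q(s),b(\tau+s)\big)\,ds .
\end{equation}
The \emph{kick function} $f$ is analytic and has mean zero. We set
\[
\sigma^2=\frac1{2\pi}\int_0^{2\pi}f^2\,d\tau .
\]
By Lemma \ref{lem:kick} below, $\sigma>0$ on an open set of admissible shapes of full measure. For such a shape, let $k\ge1$ be the largest multiplicity of a zero of $f'$. Thus $k=1$ means that $f$ is a Morse function.

\subsection{Statement of results}

Fix an admissible shape $y_*$ with $\sigma>0$, and let $\delta=\delta(\mu)>0$. We consider the following random solution of \eqref{newton}. At time $0$ the shape is $y_*$, the comet is at aphelion with $e=\delta$, the longitude $\lambda$ is uniformly distributed, and $h$ is determined by \eqref{energy}.

We say that the comet is \emph{ejected} if, as $t\to+\infty$, the vector $b$ stays bounded, $|q|\to\infty$, and $e$ tends to a negative limit. In that case let $N$ be the number of perihelion passages and $T$ the time of the last one. Let $e_0=\delta,e_1,\dots,e_{N-1}$ be the values of $e$ at successive aphelia, and put $e_n=0$ for $n\ge N$. On all other orbits we set these quantities to zero.

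Write $R=\delta/\mu$. Let $B_t=1+\sigma W_t$, where $W$ is a standard Brownian motion, and let $T_0$ be the first zero of $B$. Paths carry the topology of locally uniform convergence.

\begin{thmA}\label{thm:BM}
Suppose that, as $\mu\to0$,
\begin{equation}\label{range}
\delta/\mu\to\infty\quad\text{and}\quad\delta/\mu^{\theta}\to0,\qquad\text{where }\theta=\frac{4k-2}{4k-1}.
\end{equation}
Then the probability that the comet is ejected tends to $1$, and
\[
\Big(\big(\delta^{-1}e_{\lfloor tR^2\rfloor}\big)_{t\ge0},\ R^{-2}N\Big)\longrightarrow\big((B_{t\wedge T_0})_{t\ge0},\ T_0\big)
\]
in distribution.
\end{thmA}

To pass to physical time, define the clock $\Ac(t)=\int_0^{t}P(B_s)\,ds$ for $t\le T_0$. Let $X_t=B_{\Ac^{-1}(t)}$ for $t<\Ac(T_0)$, and $X_t=0$ afterwards. This is the diffusion absorbed at $0$ whose forward equation is
\begin{equation}\label{vW}
\partial_t n=\frac{\sigma^2}2\,\partial_x^2\Big(\frac n{P(x)}\Big).
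\end{equation}

\begin{thmA}\label{thm:time}
Assume \eqref{range} and put $t_\mu=\delta^{1/2}\mu^{-2}$. Then the process $(\delta^{-1}e(t\,t_\mu))_{t\ge0}$ converges in distribution to $X$. Moreover, for every $t>0$,
\[
\lim_{\mu\to0}\P(T\le t\,t_\mu)=\Big(1+\frac ct\Big)\exp\Big(-\frac ct\Big),\qquad c=\frac{4\sqrt2\,\pi}{\sigma^2}.
\]
\end{thmA}

When the binding energy is comparable to a single kick, the limit is a random walk.

\begin{thmA}\label{thm:RW}
Suppose that $\delta/\mu\to R_0\in(0,\infty)$. Let $\vartheta_0,\vartheta_1,\dots$ be independent and uniform on $[0,2\pi]$. Put $\Sigma_n=R_0+\sum_{j<n}f(\vartheta_j)$ and $N_0=\min\{n:\Sigma_n<0\}$. Then the probability of ejection tends to $1$, and $\big((e_n/\mu)_{n\ge0},N\big)$ converges in distribution to $\big((\Sigma_n\mathbf 1_{n<N_0})_{n\ge0},N_0\big)$. If the planet's orbit is circular and coplanar with the comet's, then
\[
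\lim_{R_0\to0}\ \lim_{\mu\to0}\ \P(N>n)=4^{-n}\binom{2n}{n}\sim\frac1{\sqrt{\pi n}} .
\]
\end{thmA}

Only one angle is random in these statements. We may therefore integrate them against any fixed density for $(y_*,e(0)/\delta)$ carried by shapes that satisfy the hypotheses. The limits become the corresponding mixtures, and the initial laws are then absolutely continuous on the aphelion section of the energy level.

The condition $k=1$, which gives $\theta=2/3$, is open. It holds for coplanar prograde shapes with a circular planet and large $p$, since the first harmonic of $f$ then dominates the others by exponentially large factors \cite{GMS}. We do not know whether it holds for almost every shape.

\subsection{Discussion of the model and previous work}

\subsubsection*{Diffusion of comets}
Van Woerkom \cite{vW} proposed in 1948 that planetary perturbations make the energies of long-period comets diffuse. This picture underlies Oort's argument for the comet cloud \cite{Oort}. Assuming that successive kicks are independent, Hammersley \cite{Ham} and Kendall and Mott \cite{KM} studied the time to ejection, and Yabushita \cite{Yab} solved \eqref{vW}. The limit law in Theorem \ref{thm:time} is the one they found for the stochastic model; see also \cite{Maj}. The $n^{-1/2}$ survival law in Theorem \ref{thm:RW} was observed numerically by Everhart \cite{Ev}. Numerical tests of the model can be found in \cite{MT}, and in \cite{MK} for hierarchical triples. To our knowledge, none of these laws had been derived from the equations of motion.

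Petrosky \cite{Pet} and Chirikov and Vecheslavov \cite{CV} approximated the dynamics by the \emph{Kepler map}
\begin{equation}\label{keplermap}
e'=e+\mu f(\tau),\qquad\tau'=\tau+P(e').
\end{equation}
Near $e=\delta$ it resembles a standard map with parameter $L\approx\mu\delta^{-5/2}$, so chaos is expected for all $\delta\ll\mu^{2/5}$. For $k=1$ we cover $\mu\lesssim\delta\ll\mu^{2/3}$. The range from $\mu^{2/3}$ to $\mu^{2/5}$ is not treated here.

\subsubsection*{Stochastic behavior in the three-body problem}
Symbolic dynamics near parabolic motions goes back to Sitnikov, Alekseev and Moser \cite{Moser}; see \cite{GMS,GMPS} for later results and \cite{GK} for Hausdorff dimension. These constructions do not describe Lebesgue typical orbits.

Chirikov \cite{Ch} conjectured that the slow variables of unstable, nearly integrable systems follow diffusion processes. The closest rigorous results that we know concern the planar elliptic restricted problem. Capi\'nski and Gidea \cite{CG} obtain Brownian motion with any prescribed drift and variance, for sets of initial conditions that are selected by symbolic dynamics and whose measure tends to zero. They leave open the identification of the limit for a fixed set of positive measure. Guardia, Kaloshin, Mart\'in and Rold\'an \cite{GKMR} obtain a diffusion along a mean motion resonance, for measures attached to a normally hyperbolic lamination.

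In Theorem \ref{thm:BM} no orbits are selected, the variance is determined by the equations, and the problem may be spatial and unrestricted. Our ensemble is fixed except for the energy scale $\delta$, which moves with $\mu$. In that respect the setting differs from the question in \cite{CG}. By reversibility, most of our orbits are hyperbolic--elliptic in both time directions. In particular, the proportion of bounded or oscillatory motions tends to zero.

\subsubsection*{Background on the proof: hyperbolicity for a finite time}
The map \eqref{keplermap} is not hyperbolic near the critical points of $f$, so the usual limit theorems do not apply to it. We follow the idea that Blumenthal, De Simoi and Zhang \cite{BDZ} used for the standard map. When the expansion $L$ diverges together with the number of iterates, one can discard the orbits that enter thin critical strips. The remaining mass is carried by standard pairs in the sense of Dolgopyat \cite{Dol04}, and these provide a filtration for a martingale approximation. Related arguments for bouncing balls appear in \cite{Dol08,DS}.

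Three further ingredients are needed. The first is a $C^2$ factorization of the true return map which keeps all errors outside the large shear. The second is a way to count irregular pairs. We cut off smoothly and control densities by their total variation, in the manner of Lasota and Yorke \cite{LY}. This allows degenerate critical points and neutral directions. For $k=1$ it reaches $o(L)$ iterates, where \cite{BDZ} has $o(L^{1/4})$. The third is a bound on the number of passages at very small energy, where the period is singular and ejection is decided.

\subsubsection*{Plan for the paper}
Section 2 derives the return map and its action on curves. Section 3 proves that the phase equidistributes conditionally on the past. Section 4 contains the martingale estimates, and the three theorems are deduced in Section 5.

\subsubsection*{Notation and conventions}
\begin{itemize}
\item All limits are taken as $\mu\to0$, and $\mu$ is always sufficiently small.
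\item Constants $C$, and those in $O(\cdot)$, depend only on $y_*$ and $\alpha$. We write $F\approx G$ if $C^{-1}\le F/G\le C$.
\item $\js=(1+s^2)^{1/2}$, and $\TV(\rho)$ is the total variation of a function $\rho$ on $\R$.
\item A \emph{window} is an interval $(2\pi j,2\pi j+2\pi)$ with $j\in\Z$.
\end{itemize}

\section{Preliminaries}

\subsection{The kick function}

The monopole and dipole terms of $V_\mu$ vanish. Hence, for bounded $b$ and away from the singularities,
\begin{equation}\label{decayV}
|\partial_q^i\partial_{b,\mu}^jV_\mu|\le C_{ij}|q|^{-3-|i|}.
\end{equation}
Put $M(\tau)=\int_\R V_0(Q(s),b(\tau+s))\,ds$. The total $s$-derivative of the integrand integrates to zero, so $f=M'$, and $f$ has mean zero. The integrand extends holomorphically in $(\tau,y)$ to a neighborhood independent of $s$, on which it is $O(\js^{-2})$. Thus $M$ and $f$ are analytic in $(\tau,y)$.

\begin{lem}\label{lem:kick}
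The admissible shapes with $\sigma=0$ form a relatively closed null set. The same is true within the families of coplanar shapes, of shapes with a circular planet, and of shapes with both properties.
\end{lem}

\begin{proof}
Since $\sigma^2$ is analytic, it suffices to find a shape with nonconstant $M$ in each component of the admissible set. Every component of each family contains intersecting pairs of conics. Therefore each component of the admissible set has a boundary point $y_\infty$ at which the conics meet.

A parabola and an ellipse have finitely many common points. So at $y_\infty$ the phases $\tau$ for which $Q(s_0)=b(\tau+s_0)$ for some $s_0$ form a finite nonempty set modulo $2\pi$. For such a phase $|Q(s)-b(\tau+s)|\le C|s-s_0|$, and Fatou's lemma gives $M(\tau)\to+\infty$ as $y\to y_\infty$. For any other phase $M(\tau)$ stays bounded.
\end{proof}

From now on $J=(y,h)$ ranges over a small coordinate ball $\Jc$ centered at $J_*=(y_*,-\frac12)$. We write $b(\lambda,J)$ for the position of the planet, and define $f(\tau,J)$ by \eqref{kick} with this $b$. As above, $f(\cdot,J)$ has mean zero for every $J$. We write $f_\tau=\partial_\tau f$.

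If $\Jc$ is small, the circle splits into finitely many arcs, on each of which some $|\partial_\tau^jf|$ with $1\le j\le k+1$ is bounded below uniformly in $J$. Recall the sublevel estimate \cite{CCW}: if $|\varphi^{(j)}|\ge1$ on an interval, then $\{|\varphi|\le t\}$ has measure at most $C_jt^{1/j}$ there. With $\kappa=1/k$ it gives, in any window and for all $J\in\Jc$, $a\in\R$ and $t>0$,
\begin{equation}\label{sublevel}
\big|\{\tau:|f_\tau|\le t\}\big|\le Ct^\kappa,\qquad
\big|\{\tau:|f-a|\le t\}\big|\le Ct^{1/(k+1)}.
\end{equation}

\subsection{Choice of scales}

In all three theorems $R$ is bounded below and $\mu R^{4k-1}\to0$. Choose an integer $H=H(\mu)$ such that
\[
H/R\to\infty,\qquad H\ge\log(1/\mu),\qquad\mu H^{4k-1}\to0 .
\]
We will follow orbits for at most $H^2$ revolutions, while $e/\mu$ is at most of order $H$. Put
\[
\eps=\mu H,\qquad\eta=H^{-1/2},\qquad L_U=\mu^{-3/2}U^{-5/2},\qquad\Delta_U=L_U^{-\kappa/2}+\eps .
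\]
Here $L_U$ is the expansion at energy $\mu U$. Since $\eps H^{4k-2}\to0$, we can choose a threshold $w=w(\mu)$ for the critical strips so that
\begin{equation}\label{w}
\eps w^{\kappa-2}\to0,\qquad H^2w^\kappa\to0 .
\end{equation}
These choices give
\begin{equation}\label{small}
\eps=o(w),\qquad\eps=o(\eta),\qquad H^2\eps\to0,\qquad L_H^{-1}=\eps(\mu H^3)^{1/2}=o(\eps).
\end{equation}
They also give
\begin{equation}\label{Delta}
\sup_{1\le U\le2H}H^2\Delta_U/U\to0 .
\end{equation}
Indeed, $U^{-1}L_U^{-\kappa/2}$ is a multiple of a power of $U$, so only the endpoints need checking. At $U=1$ we have $H^2\mu^{3/(4k)}\to0$, because $8k/3\le4k-1$. At $U=2H$ we use $H^2L_H^{-\kappa}\le H^2w^\kappa\to0$.

\subsection{Coordinate change}

Write the state of the comet as $(q,\dot q)=(Q,Q_s)(s,e,J)$, where $Q$ is the osculating Kepler motion and $s$ is the time from its perihelion. We work in the region
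\[
\Dc=\{|e|\le\bar e,\ \ |2e|^{3/2}|s|\le4,\ \ J\in\Jc\},
\]
where $\bar e$ is a small constant. For $e>0$ it contains the aphelia $s=\pm P(e)/2$ in its interior. Let $\Wc^a$ be the class of smooth functions of $(\lambda,s,e,J,\mu)$ that satisfy, on $\Dc$ and for all $i,j,l$,
\[
|\partial_s^i\partial_e^j\partial^l_{\lambda,J,\mu}F|\le C_{ijl}\js^{a-i+2j/3}.
\]

\begin{lem}\label{lem:kepler}
We have $Q\in\Wc^{2/3}$ and $|Q|\approx\js^{2/3}$.
\end{lem}

\begin{proof}
We use the universal anomaly $x$; see \cite{Danby}. With the functions $c_j(\xi)=\sum_{i\ge0}(-\xi)^i/(2i+j)!$ evaluated at $\xi=2ex^2$,
\begin{gather*}
s=px+(1-2ep)x^3c_3,\qquad|Q|=\partial_xs=p+(1-2ep)x^2c_2,\\
Q=(p-x^2c_2)\,\mathbf n_1+\sqrt{2p(1-ep)}\;xc_1\,\mathbf n_2 .
\end{gather*}
The number $|\xi|^{1/2}$ is the modulus of the eccentric or hyperbolic anomaly, and $|2e|^{3/2}|s|$ is that of the mean anomaly. Kepler's equation gives $|\xi|\le25<4\pi^2$ on $\Dc$. Hence $c_2,c_3\approx1$, so that $|Q|\approx\langle x\rangle^2$ and $\js\approx\langle x\rangle^3$. Also $e=O(\langle x\rangle^{-2})$.

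Say that a function of $(x,e,J)$ has order $d$ if its derivatives $\partial_x^i\partial_e^j\partial_J^l$ are $O(\langle x\rangle^{d-i+2j})$. Then $\xi$, $s$, $Q$ and $|Q|^{-1}$ have orders $0$, $3$, $2$ and $-2$. The partial derivatives in the variables $(s,e,J)$ are
\[
|Q|^{-1}\partial_x,\qquad\partial_e-(\partial_es)|Q|^{-1}\partial_x,\qquad\partial_J-(\partial_Js)|Q|^{-1}\partial_x .
\]
They change the order by $-3$, $2$ and $0$ respectively, which proves the lemma.
\end{proof}

For small $\bar e$ and $\Jc$, admissibility keeps $\Dc$ away from the singularities of $V_\mu$. By \eqref{decayV}, we have $V_\mu,\nabla_bV_\mu\in\Wc^{-2}$ and $F:=\nabla_qV_\mu\in\Wc^{-8/3}$. Let $\omega(e)=(1-2\beta e)^{3/2}$.

\begin{lem}\label{lem:gauss}
On the level \eqref{energy}, the equations of motion take the form
\[
\dot e=-\mu\,Q_s\cdot F\in\mu\Wc^{-3},\quad\ \dot J\in\mu\Wc^{-2},\quad\ \dot s-1\in\mu\Wc^{-1},\quad\ \dot\lambda-\omega(e)\in\mu\Wc^{-2}.
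\]
\end{lem}

\begin{proof}
The first formula is immediate. The angular momentum $\mathbf c=q\times\dot q$ and the Laplace vector $\mathbf a=\dot q\times\mathbf c-q/|q|$ satisfy
\[
\dot{\mathbf c}=\mu\,Q\times F,\qquad\dot{\mathbf a}=\mu\,F\times\mathbf c+\mu\,Q_s\times(Q\times F).
\]
Both right-hand sides lie in $\mu\Wc^{-2}$, and $p,\mathbf n_1,\mathbf n_2$ are smooth functions of $(\mathbf c,\mathbf a)$. The elements of the planet are smooth functions of $(b,\dot b)$. So their time derivatives, and also $\dot\lambda-(-2h)^{3/2}$, lie in $\mu\Wc^{-2}$. By \eqref{energy},
\[
(-2h)^{3/2}-\omega(e)=(-2h)^{3/2}-(-2h+2\mu\beta V_\mu)^{3/2}\in\mu\Wc^{-2}.
\]
Finally, differentiating $\dot q=Q_s$ in time gives
\[
(\dot s-1)Q_{ss}=\mu F-Q_{se}\dot e-Q_{sJ}\dot J\in\mu\Wc^{-7/3}.
\]
Since $Q_{ss}=-Q/|Q|^3$, we conclude by taking the scalar product with $-|Q|Q\in\Wc^{4/3}$.
\end{proof}

We use the expressions just obtained to extend the vector field off the level \eqref{energy}. This lets us treat all coordinates as independent, while every orbit that we follow lies on the level and solves \eqref{newton}.

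Lift $\lambda$ to $\R$, take it as the independent variable, and replace $s$ by
\[
\tau=\lambda-\omega(e)s .
\]
By Lemma \ref{lem:gauss}, $d\tau/d\lambda$ and $dJ/d\lambda$ lie in $\mu\Wc^{-1}$, and $g:=\mu^{-1}de/d\lambda\in\Wc^{-3}$. Regard $g$ as a function of $(\lambda,\tau,e,J,\mu)$, and let $g_0(\lambda,\tau,J)$ be its value at $e=\mu=0$. Define
\[
\Gamma(\lambda,\tau,J)=\int_{-\infty}^\lambda g_0(\lambda',\tau,J)\,d\lambda',\qquad u=\frac e\mu-\Gamma,\qquad z=(\tau,u,J).
\]
Thus $u$ is the rescaled energy with the current kick removed. The integral of $g_0$ over the whole line is $f(\tau,J)$. Hence $\Gamma$ and its derivatives are bounded, and
\begin{equation}\label{tails}
\Gamma=O(\js^{-2})\ \text{ for }s\le0,\qquad\Gamma-f=O(\js^{-2})\ \text{ for }s\ge0,
\end{equation}
with the same bounds for derivatives.

\begin{lem}\label{lem:flow}
Consider an orbit segment from $(\lambda_1,z_1)$ to $(\lambda_2,z_2)$ that stays in $\Dc$ and on which $|u|\le3H$ and $|s|\le4(\mu\eta)^{-3/2}$. Then $z_2-z_1$, together with its first and second derivatives in $(\lambda_1,z_1,\lambda_2)$, is $O(\eps)$.
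\end{lem}

\begin{proof}
Write the equations as $dz/d\lambda=Z(\lambda,z)$. The $u$-component of $Z$ is
\[
g-g_0-\Gamma_\tau\frac{d\tau}{d\lambda}-\Gamma_J\frac{dJ}{d\lambda}.
\]
We have $e=O(\eps)$. By the mean value theorem in $e$ and then in $\mu$, the difference $g-g_0$ and its derivatives in $(\lambda,\tau,J)$ at fixed $e$ are $O(\eps\js^{-7/3})$. A derivative in $(\lambda,z)$ that acts through $e=\mu(u+\Gamma)$ costs a factor $O(\mu\js^{2/3})$. Therefore
\[
|Z|+|DZ|+|D^2Z|\le C\mu\js^{-1}\big(1+\mu\js^{2/3}\big)^2+C\eps\js^{-7/3}.
\]
Since $ds/d\lambda\approx1$, both the supremum and the integral of the right-hand side along the segment are $O(\mu\log(1/\mu)+\mu\eta^{-2}+\eps)=O(\eps)$. Gronwall's inequality for the first and second variational equations now bounds the derivatives in $z_1$. The derivatives in $\lambda_1,\lambda_2$ are bounded by these estimates and the values of $Z,DZ$ at the endpoints.
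\end{proof}

\subsection{The return map}

The perihelion section is $\{s=0\}=\{\lambda=\tau\}$, and $z$ is a coordinate on it. Put
\[
v=v(z)=u+f(\tau,J),\qquad\Theta(u)=\omega(\mu u)P(\mu u)=2\pi\Big(\frac1{2\mu u}-\beta\Big)^{3/2}.
\]
For $0<u\le3H$ we have $|\Theta'(u)|\approx L_u$ and $|\Theta''(u)|\approx L_u/u$. Define a tilt and a shear by
\[
\Tc(\tau,u,J)=(\tau,u+f(\tau,J),J),\qquad\Sc(\tau,u,J)=(\tau+\Theta(u),u,J).
\]

\begin{prop}\label{prop:return}
Let $z$ be a point of the section with $0<u\le2H$ and $J$ in the ball $\frac12\Jc$.
\begin{enumerate}
\item[(a)] If $v\ge\eta$, the comet passes one aphelion and returns to the section at a point $\Pc(z)$, after a time $(1+o(1))P(\mu v)$. Along the way $e/\mu=v+O(1)$, and at the aphelion $e/\mu=v+O(\eps)$. In a neighborhood of $z$,
\[
\Pc=\Psi\circ\Sc\circ\Phi,\qquad\|\Phi-\Tc\|_{C^2}+\|\Psi-\mathrm{id}\|_{C^2}=O(\eps).
\]
\item[(b)] If $v\le-\eta$, the comet is ejected with no further perihelion passage, and $e=O(\mu)$ at all later times.
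\end{enumerate}
\end{prop}

\begin{proof}
In both cases follow the orbit for $0\le s\le3.5\,|2\mu v|^{-3/2}$. As long as it stays in $\Dc$, Lemma \ref{lem:flow} and \eqref{tails} show that $z$ moves by $O(\eps)$ and
\begin{equation}\label{leg}
e/\mu=v+O(\eps+\js^{-2}).
\end{equation}
If $s\le\eps^{-1/2}$, then $|2e|^{3/2}s=O(\eps)$. If $s\ge\eps^{-1/2}$, then $e=(1+o(1))\mu v$ because $\eps=o(\eta)$, and so $|2e|^{3/2}s\le3.5+o(1)$. Hence the orbit does not leave $\Dc$.

(a) The radial velocity is that of the osculating orbit. It is positive until the mean anomaly $(2e)^{3/2}s$ reaches $\pi$, say at $\lambda=\lambda_*$. We use this \emph{same} value $\lambda_*$ for all nearby orbits, and let $\Phi(z)$ be the value of $(\tau,e/\mu,J)$ there. At $\lambda_*$ we have $\js^{-2}=O(\eps^3)$. So Lemma \ref{lem:flow} and \eqref{tails} give the bound on $\Phi-\Tc$.

Now count $s$ from the next perihelion. This replaces $s$ by $s-P(e)$ and $\tau$ by $\tau+\Theta(e/\mu)$, which is exactly the map $\Sc$.

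Let $\Psi$ subtract $\Gamma$ from the second coordinate and then follow the flow to $s=0$. On this leg \eqref{leg} holds again, and the orbit stays in $\Dc$ for the same reason as before. The bound on $\Psi-\mathrm{id}$ follows from \eqref{tails}, Lemma \ref{lem:flow}, and the implicit function theorem applied to the arrival condition $\lambda=\tau$.

For $|s|\ge\eps^{-1/2}$ we have $s\dot e/e=O(\eps/\eta)$. So the mean anomaly increases there, and there is only one aphelion. The return time is as stated because $\dot s=1+O(\mu)$.

(b) Put $E=\mu|v|$. Since $u>0$, we have $E=O(\mu)$. At the end of the leg considered above, $e=-(1+o(1))E$, and $r=|q|$ satisfies $\dot r>0$ and $r=r_0\approx1/E$. Count time from this moment. As long as $-2E\le e\le-E/2$ and the elements of the planet remain in their range,
\[
\tfrac12\,\frac{d^2}{dt^2}r^2=\frac1r-2e+O(\mu r^{-3})\ge E .
\]
Thus $r^2\ge r_0^2+Et^2$ and $\int r^{-3}dt=O(E^{3/2})$. The derivatives of $e$ and of the planet's elements are $O(\mu r^{-3})$, so their total variation is $O(\mu E^{3/2})=o(E)$. The assumed bounds therefore persist for all time, and $e$ converges to a negative limit.
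\end{proof}

Each return changes $J$ by $O(\eps)$. Our orbits start at $J_*+O(\eps)$ and are followed for at most $H^2$ returns. By \eqref{small} we always have $J=J_*+o(1)$, so the hypothesis on $J$ will hold automatically.

\subsection{u-curves and predominant hyperbolicity}

\begin{defn}
A \textbf{u-curve} is a $C^2$ graph $\gamma(\tau)=(\tau,u(\tau),J(\tau))$ in the section, over a bounded open interval of $\R$, such that
\[
0<u\le2H,\qquad|u'|,|J'|\le C_0\eps,\qquad|u''|,|J''|\le1 .
\]
Here $C_0$ is a sufficiently large constant.
\end{defn}

\begin{lem}\label{lem:ucurve}
Let $\gamma$ be a u-curve on which $\eta\le v\le H$ and $|f_\tau|\ge w$. Then $\Pc(\gamma)$ is a u-curve. The $\tau$-coordinate $G(\tau)$ of $\Pc(\gamma(\tau))$ satisfies
\begin{equation}\label{G}
|G'|\approx L_v|f_\tau|,\qquad\frac{|G''|}{|G'|^2}\le C\Big(\frac1{L_vf_\tau^2}+\frac1{vL_v}+\eps\Big).
\end{equation}
\end{lem}

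\begin{proof}
The estimates are local, so we may use the factorization in Proposition \ref{prop:return}. Write $\Phi\circ\gamma=(\hat\tau,\hat u,\hat J)$. Its second derivative is bounded, and by \eqref{small},
\[
\hat u=(1+o(1))v,\qquad\hat\tau'=1+O(\eps),\qquad\hat u'=(1+o(1))f_\tau,\qquad\hat J'=o(|f_\tau|).
\]
After the shear the phase is $\tilde\tau=\hat\tau+\Theta(\hat u)$. Since $L_v|f_\tau|\ge w/\eps\to\infty$,
\[
|\tilde\tau'|\approx L_v|f_\tau|,\qquad|\tilde\tau''|\le CL_v(1+f_\tau^2/v).
\]
Put $\xi=(\hat u,\hat J)$, so that $|\xi'|\le C|f_\tau|$. Using $L_v\ge L_H$ and $vL_v\ge L_H$, we find
\[
\Big|\frac{d\xi}{d\tilde\tau}\Big|\le\frac C{L_v}=o(\eps),\qquad
\Big|\frac{d^2\xi}{d\tilde\tau^2}\Big|\le\frac{|\xi''|}{|\tilde\tau'|^2}+\frac{|\xi'||\tilde\tau''|}{|\tilde\tau'|^3}\le\frac C{L_v^2f_\tau^2}+\frac C{vL_v^2}=o(1).
\]
Applying $\Psi$ changes these two derivatives by $O(\eps)$, with a constant independent of $C_0$. It also gives
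\[
G'=(1+O(\eps))\tilde\tau',\qquad G''=(1+O(\eps))\tilde\tau''+O(\eps|\tilde\tau'|^2).
\]
This proves \eqref{G}. In particular $G$ is monotone, so the image is a graph. It is a u-curve if $C_0$ is large.
\end{proof}

\subsection{Standard pairs}

\begin{defn}
A \textbf{standard pair} $(\gamma,\rho)$ consists of a u-curve and a function $\rho\ge0$ of bounded variation on $\R$ that vanishes outside the interval of $\gamma$. We identify it with the measure $\rho\,d\tau$ on $\gamma$. A \textbf{standard family} is a countable collection of standard pairs with $\sum\int\rho\le1$ and $\sum\TV(\rho)\le1$.
\end{defn}

Densities are not normalized, and $\TV(\rho)$ includes the jumps at the ends of the curve. The supremum of $\rho$ on a window is at most its average plus its variation there. So, if we cut a standard family along all windows $I$, then
\begin{equation}\label{cut}
\sum_{(\gamma,\rho)}\sum_I\TV(\rho\mathbf 1_I)\le4 .
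\end{equation}

\section{Images of standard pairs and equidistribution}

\subsection{Pushing forward standard pairs}

Fix a smooth nondecreasing function $\zeta$ that vanishes exactly on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For $w\le w'\le1$ and $1\le U\le H$ define
\[
\chi_{w',U}(z)=\zeta(|f_\tau|/w')\,\zeta(v/\eta)\,\zeta(U/v),
\]
with value $0$ for $v\le0$. Put $\chi=\chi_{w,H}$, and note that $\chi_{w',U}\le\chi$.

\begin{lem}\label{lem:push}
Let $(\gamma,\rho)$ be a standard pair whose interval lies in one window.
\begin{enumerate}
\item[(a)] For $t\ge\eps$, the set $\{|f_\tau|\le t\}$ has mass at most $Ct^\kappa\TV(\rho)$.
\item[(b)] The image under $\Pc$ of the measure $\chi_{w',U}\,\rho\,d\tau$ is a sum of standard pairs $(\gamma_i,\rho_i)$, where the $\gamma_i$ are the images of the components of $\gamma\cap\{\chi>0\}$. Moreover,
\[
\sum_i\TV(\rho_i)\le C\big(L_U^{-1}(w')^{\kappa-2}+\eps\big)\TV(\rho).
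\]
\end{enumerate}
\end{lem}

\begin{proof}
Along $\gamma$ the variable $J$ changes by $O(\eps)$. So \eqref{sublevel} gives
\begin{equation}\label{subcurve}
\big|\{\tau:|f_\tau(\tau,J(\tau))|\le t\}\big|\le Ct^\kappa\qquad\text{for }t\ge\eps .
\end{equation}
Since $\sup\rho\le\TV(\rho)$, this proves (a).

The $\gamma_i$ are u-curves by Lemma \ref{lem:ucurve}. On the corresponding component we have $\rho_i\circ G=a\rho$, where $a=\chi_{w',U}/|G'|$. We extend $a$ continuously by zero to the rest of $\gamma$. Total variation is invariant under monotone changes of variable, so
\[
\sum_i\TV(\rho_i)\le\Big(\sup a+\int|a'|\,d\tau\Big)\TV(\rho).
\]
On the support of $a$ we have $L_v\ge L_U$ and $vL_v\ge L_U$. There $v'=(1+o(1))f_\tau$, so the derivative of $\chi_{w',U}$ along $\gamma$ is $O(|f_\tau|^{-1}+|f_\tau|/v)$. As $f_\tau$ is bounded, \eqref{G} yields
\[
a\le\frac C{L_Uw'},\qquad|a'|\le\frac C{L_Uf_\tau^2}\,\mathbf 1_{|f_\tau|\ge w'}+C\eps .
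\]
By \eqref{subcurve} and a dyadic decomposition, the integral of $f_\tau^{-2}$ over $\{|f_\tau|\ge w'\}$ is at most $C(w')^{\kappa-2}$. Also $1/w'\le(w')^{\kappa-2}$. This proves (b).
\end{proof}

\subsection{Iterated standard pairs}

Let $\lambda_0\in\R$ be the lifted initial longitude. We take it to be the sum of two independent uniform variables on $[0,\ell]$, where $\ell\ge1/\eps$ is a multiple of $2\pi$. Then $\lambda_0$ is uniform modulo $2\pi$, and its density has total variation at most $2\eps$.

Number the perihelion passages $n=0,1,\dots$, and let $z_n=(\tau_n,u_n,J_n)$ and $v_n=v(z_n)$. At time zero $s=-P(\delta)/2$. By \eqref{energy} and the implicit function theorem, $h+\frac12$ is $O(\eps)$ in $C^2$ as a function of $\lambda_0$. The argument used for $\Psi$ in Proposition \ref{prop:return} then gives
\[
z_0=\big(\lambda_0+\tfrac12\Theta(R),\,R,\,J_*\big)+O(\eps)\quad\text{in }C^2 .
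\]
Thus the law of $z_0$ is a single standard pair, with $\TV(\rho)=O(\eps)$.

We realize the cutoff $\chi$ by discarding orbits at random. Let $\xi_0,\xi_1,\dots$ be uniform on $[0,1)$, independent of each other and of $\lambda_0$. Set
\[
K=\min\{n:\xi_n\ge\chi(z_n)\ \text{ or }\ n=H^2\},\qquad A_n=\{K\ge n\}.
\]
The variables $\xi_n$ do not affect the motion. They only decide when we stop following it. By Proposition \ref{prop:return}, the point $z_n$ is defined for $n\le K$, and
\begin{equation}\label{step}
\eta<v_n<H,\qquad u_{n+1}=v_n+O(\eps)\qquad\text{for }n<K .
\end{equation}
Define open sets of initial longitudes by
\[
O_0=(0,2\ell),\qquad O_{n+1}=\{\lambda_0\in O_n:\tau_n\notin2\pi\Z,\ \chi(z_n)>0\}.
\]

\begin{prop}\label{prop:family}
For $n\le H^2$, the law of $z_n$ restricted to $A_n$ is a standard family, whose curves are the diffeomorphic images of the components of $O_n$. Moreover,
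\begin{equation}\label{strip}
\P\big(A_n,\ |f_\tau(\tau_n,J_n)|\le t\big)\le Ct^\kappa\qquad\text{for }t\ge\eps .
\end{equation}
\end{prop}

\begin{proof}
The first assertion holds for $n=0$. To pass from $n$ to $n+1$ we cut along windows, multiply by $\chi$, and apply $\Pc$. The mass does not increase. By \eqref{cut} and Lemma \ref{lem:push}(b), the new total variation is at most $C(L_H^{-1}w^{\kappa-2}+\eps)$. This is less than $1$ by \eqref{w} and \eqref{small}, which completes the induction. The bound \eqref{strip} follows from \eqref{cut} and Lemma \ref{lem:push}(a).
\end{proof}

\subsection{Filtration by u-curves}

An \emph{$n$-atom} is an event $A_n\cap\{\lambda_0\in O,\ \tau_n\in I\}$, where $O$ is a component of $O_n$ and $I$ is a window. Let $\Fc_n$ be generated by the $n$-atoms, the null sets, and all measurable subsets of $\{K<n\}$. Up to a null set, an $n$-atom is a union of $(n+1)$-atoms and a subset of $\{K=n\}$. So the $\Fc_n$ form a filtration.

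On $A_n$, let $\bar u_n$ and $\bar J_n$ be the conditional expectations of $u_n$ and $J_n$ given $\Fc_n$. By the definition of a u-curve,
\begin{equation}\label{atom}
u_n=\bar u_n+O(\eps),\qquad J_n=\bar J_n+O(\eps).
\end{equation}
On $A_n$, let $d_n$ be the $L^1$ distance between the uniform density and the conditional density of $\tau_n$ modulo $2\pi$ given $\Fc_n$. Put $d_n=0$ outside $A_n$.

\begin{prop}[Equidistribution]\label{prop:equi}
For $n\le H^2$ and $1\le U\le2H$,
\[
\E\big(d_n\mathbf 1_{\bar u_n\le U}\big)\le C\Delta_U .
\]
\end{prop}

\begin{proof}
For a window $I$, put $[\rho]_I=\int_I|\rho-\rho_I|$, where $\rho_I$ is the average of $\rho$ over $I$. This seminorm is bounded by $2\int_I|\rho|$, and also by $2\pi$ times the variation of $\rho$ inside $I$. The expectation in question is the sum of $[\rho]_I$ over the $n$-atoms with $\bar u_n\le U$, where $\rho$ runs over the densities of the $n$-th family. For $n=0$ this sum is $O(\eps)$.

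For $n\ge1$ we widen the critical strips at the last step only. Put
\[
w'=\max(w,L_U^{-1/2}),\qquad U'=\min(4U,H).
\]
Write $\rho=\rho^\sharp+\rho^\flat$, where $\rho^\sharp$ is obtained by using $\chi_{w',U'}$ in place of $\chi$ at step $n-1$. Then $\rho^\flat\ge0$. By \eqref{cut} and Lemma \ref{lem:push}(b),
\[
\sum[\rho^\sharp]_I\le C\big(L_U^{-1}(w')^{\kappa-2}+\eps\big)\le C\Delta_U .
\]
On the atoms under consideration $v_{n-1}\le2U$, and so $\zeta(U'/v_{n-1})=\zeta(H/v_{n-1})$. If $w'=w$, it follows that $\rho^\flat$ vanishes on them. Otherwise, the mass of $\rho^\flat$ on them comes from points with $|f_\tau(\tau_{n-1},J_{n-1})|\le2L_U^{-1/2}$. By \eqref{strip} it is at most $CL_U^{-\kappa/2}$.
\end{proof}

\section{Invariance principle}

\subsection{Martingale difference approximation}

Define
\[
Y_n=\E\big(f(\tau_n,J_n)\mathbf 1_{A_n}\,\big|\,\Fc_{n+1}\big),\qquad S_n=R+\sum_{j<n}Y_j .
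\]
On $\{K\le n\}$ the conditioning has no effect. On $A_{n+1}$, \eqref{step} and \eqref{atom} give $f(\tau_n,J_n)=\bar u_{n+1}-\bar u_n+O(\eps)$. Hence $Y_n=(f(\tau_n,J_n)+O(\eps))\mathbf 1_{A_n}$. Since $H^2\eps\to0$, we have uniformly
\begin{equation}\label{shadow}
u_n=S_n+o(1),\qquad v_n=S_{n+1}+o(1)\qquad\text{for }n\le K .
\end{equation}
The function $f(\cdot,\bar J_n)$ has mean exactly zero, and $\bar J_n=J_*+o(1)$. Therefore
\begin{equation}\label{moments}
\E(Y_n|\Fc_n)=O(d_n+\eps),\qquad\E(Y_n^2|\Fc_n)=(\sigma^2+o(1))\mathbf 1_{A_n}+O(d_n).
\end{equation}
Let $C_1=\sup|f|+2$. Then $|Y_n|\le C_1$ and $S_n\ge-C_1$ for all $n$.

\subsection{Passages at small energy}

\begin{lem}\label{lem:occupation}
For every $U\ge1$, we have $\E\,\#\{n\le K:u_n\le U\}\le CU^2$.
\end{lem}

\begin{proof}
As $K\le H^2$, we may assume $C_1\le U\le H/2$. Consider the concave function $\psi(x)=-(3U-x)_+^2$. It satisfies
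\[
\psi(S_{n+1})-\psi(S_n)\le\psi'(S_n)Y_n-Y_n^2\,\mathbf 1_{S_n\le2U}.
\]
We have $|\psi(S_n)|\le16U^2$ and $|\psi'(S_n)|\le8U$. By \eqref{shadow}, the right-hand side vanishes unless $A_n$ occurs and $\bar u_n\le4U$. Sum over $n\le H^2$ and take expectations. By \eqref{moments} and Proposition \ref{prop:equi},
\[
\frac{\sigma^2}2\,\E\,\#\{n\le K:S_n\le2U\}\le16U^2+CUH^2\Delta_{4U}.
\]
The last term is $o(U^2)$ by \eqref{Delta}, and \eqref{shadow} completes the proof.
\end{proof}

\begin{lem}\label{lem:exit}
\begin{enumerate}
\item[(a)] For each fixed $t\in(0,1)$,
\[
\limsup_{\mu\to0}\ \P\big(|v_n|\le t\text{ for some }n\le K\big)\le Ct^{1/(k+1)} .
\]
\item[(b)] With probability tending to $1$, either $K=H^2$, or $v_K>H/2$, or $v_K<-\eta$. In the last case the comet is ejected and $N=K+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The inequality $|v_n|\le t$ forces $\bar u_n\le C_1$ and $|\bar u_n+f(\tau_n,\bar J_n)|\le2t$. By \eqref{sublevel}, its conditional probability on $A_n$ is at most $(Ct^{1/(k+1)}+d_n)\mathbf 1_{\bar u_n\le C_1}$. Sum over $n$. Lemma \ref{lem:occupation} and Proposition \ref{prop:equi} give the bound $Ct^{1/(k+1)}+CH^2\Delta_{C_1}$, and the second term tends to zero by \eqref{Delta}.

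(b) If $K<H^2$, then $\chi(z_K)<1$. So $|f_\tau(\tau_K,J_K)|<2w$, or $v_K>H/2$, or $v_K<2\eta$. The first possibility has probability $O(H^2w^\kappa)=o(1)$, by \eqref{strip} and \eqref{w}. By (a), the probability that $|v_K|\le2\eta$ also tends to zero. The last assertion is Proposition \ref{prop:return}(b).
\end{proof}

\subsection{Limit theorems for the approximation}

We continue the sum beyond time $K$ with independent kicks. Let $\vartheta_0,\vartheta_1,\dots$ be independent uniform angles, independent of all the variables above, and adjoin $\vartheta_0,\dots,\vartheta_{n-1}$ to $\Fc_n$. Put
\[
\tilde Y_n=Y_n+f(\vartheta_n,J_*)\mathbf 1_{K<n},\qquad\tilde S_n=R+\sum_{j<n}\tilde Y_j .
\]

\begin{prop}\label{prop:clt}
\begin{enumerate}
\item[(a)] For fixed $n$, the vector $(\tilde Y_0,\dots,\tilde Y_n)$ converges in distribution to $(f(\vartheta_j,J_*))_{j\le n}$.
\item[(b)] If $R\to\infty$, then $(R^{-1}\tilde S_{\lfloor tR^2\rfloor})_{t\ge0}$ converges in distribution to $B$.
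\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{prop:equi} with $U=2H$, together with \eqref{Delta}, gives $\E(d_n+\eps)=o(1/H)$ uniformly in $n$.

(a) For a bounded Lipschitz function $\varphi$,
\[
\E(\varphi(\tilde Y_n)|\Fc_n)=\E\,\varphi(f(\vartheta_0,J_*))+O(d_n)+o(1).
\]
The variables $\tilde Y_0,\dots,\tilde Y_{n-1}$ are $\Fc_n$-measurable, so the claim follows by induction.

(b) We use the martingale invariance principle in the following form \cite{Hel}. Suppose that, for each $\mu$, the $D_n$ are martingale differences bounded by a fixed constant, and that for each $t>0$
\[
R^{-2}\sum_{n<tR^2}\E(D_n^2|\Fc_n)\to\sigma^2t\quad\text{in probability}.
\]
Then $R^{-1}\sum_{n<tR^2}D_n$ converges in distribution, as a process, to $\sigma W_t$.

Take $D_n=\tilde Y_n-\E(\tilde Y_n|\Fc_n)$. By \eqref{moments}, its conditional variance is $\sigma^2+o(1)+O(d_n)$, so the hypothesis holds. The drift is negligible, because
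\[
R^{-1}\sum_{n<tR^2}\E\big|\E(\tilde Y_n|\Fc_n)\big|=o(R/H)\to0 .\qedhere
\]
\end{proof}

\section{Diffusive limit for the comet}

Recall from Proposition \ref{prop:return} that the energy at the aphelion preceding passage $n\le K$ is $\mu(u_n+O(\eps))$.

\begin{proof}[Proof of Theorem \ref{thm:BM}]
By Proposition \ref{prop:clt}(b), every sequence $\mu\to0$ has a subsequence along which $(R^{-1}\tilde S_{\lfloor\cdot R^2\rfloor},K/R^2)$ converges in distribution to a pair $(B,T_1)$ with $T_1\in[0,\infty]$. By Skorokhod's representation theorem we may treat the convergence as almost sure.

For $n\le K$ we have $\tilde S_n=S_n\ge-C_1$. Almost surely $B$ takes negative values immediately after $T_0$, so $T_1\le T_0<\infty$. Hence $K/R^2$ and $\max_{n\le K}v_n/R$ are bounded in probability. As $H/R\to\infty$, the first two alternatives in Lemma \ref{lem:exit}(b) have probability tending to zero.

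So, with probability tending to $1$, the comet is ejected, $N=K+1$, and $v_K<0$. The last inequality gives $|S_K|\le C_1$. Thus $B_{T_1}=0$, and therefore $T_1=T_0$. The theorem now follows from \eqref{shadow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
We first identify the law of $\Ac(T_0)$. By It\^o's formula, the process $4B^{1/4}$, run with the clock $\sigma^2\int B^{-3/2}$, solves $d\varrho=dW-\frac3{2\varrho}\,dt$. It is therefore a Bessel process of dimension $-2$ started at $4$. A Bessel process of dimension $d<2$ started at $\varrho_0$ hits zero at a time distributed as $\varrho_0^2/(2\Xi)$, where $\Xi$ has the gamma law of shape $1-d/2$ \cite{GY}. Since $P(x)=\pi2^{-1/2}x^{-3/2}$, we find that $\Ac(T_0)$ is distributed as $c/\Xi$, where $\P(\Xi\ge x)=(1+x)\exp(-x)$. This is the law in the statement. In particular $\Ac(T_0)$ is finite.

Next we prove that the clock converges. Note that $P(\mu u)=t_\mu R^{-2}P(u/R)$. By Proposition \ref{prop:return}, passage $n\le K$ occurs, in units of $t_\mu$, at the time
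\begin{equation}\label{clock}
(1+o(1))\,R^{-2}\sum_{j=1}^nP(u_j/R)+O(R^{-2}).
\end{equation}
Fix $a\in(0,1)$. By Lemma \ref{lem:occupation}, the terms with $j\le K$ and $1\le u_j\le aR$ have total expectation at most
\[
CR^{-1/2}\sum_{1\le2^i\le2aR}2^{2i}\,2^{-3i/2}\le C\sqrt a .
\]
By the same lemma, the number of terms with $u_j<1$ is bounded in probability. By \eqref{step} and Lemma \ref{lem:exit}(a), so is $\max_{1\le j\le K}1/u_j$. These terms therefore contribute $O(R^{-1/2})$ in probability.

Now replace $P(x)$ by $P(\max(x,a))$ in \eqref{clock}, and take $n=\lfloor tR^2\rfloor\wedge K$. By the proof of Theorem \ref{thm:BM}, the result converges to $\int_0^{t\wedge T_0}P(\max(B_s,a))\,ds$, uniformly in $t$ and jointly with the path and with $K/R^2$. Letting $a\to0$, and using the estimates just given, we obtain the same convergence of \eqref{clock} to $\Ac(t\wedge T_0)$. In particular $T/t_\mu$ converges in distribution to $\Ac(T_0)$.

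Finally, $e/\delta=u_n/R+O(1/R)$ on the leg that ends at passage $n$, and $e/\delta=O(1/R)$ after the last passage. Since $\Ac$ is a homeomorphism of $[0,T_0]$ onto its image, the inverse clocks also converge uniformly. This gives the convergence of $\delta^{-1}e(t\,t_\mu)$ to $X_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RW}]
Fix $n$. On $\{K\le n\}$ the first two alternatives of Lemma \ref{lem:exit}(b) are impossible for small $\mu$. By \eqref{step} we have $v_j>0$ for $j<K$. So, with probability tending to $1$, one of two things happens. Either $K>n$ and $v_0,\dots,v_n>0$, or $K\le n$ is the first index with $v_K<0$, the comet is ejected, and $N=K+1$.

By \eqref{shadow}, $v_j=\tilde S_{j+1}+o(1)$ for $j\le K$. By Proposition \ref{prop:clt}(a), $(\tilde S_j)_{j\le n+1}$ converges in distribution to $(\Sigma_j)_{j\le n+1}$. The variables $\Sigma_j$ with $j\ge1$ have no atoms, by \eqref{sublevel}, so their signs converge as well. A nondegenerate random walk with mean zero almost surely becomes negative. Letting $n\to\infty$ therefore proves the first two assertions.

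For a coplanar shape with a circular planet, measure $\lambda$ from $\mathbf n_1$. Reflection in the axis of the parabola shows that $M$ is even, so $f$ is odd. The steps of the walk thus have a symmetric law without atoms. For such a walk, Sparre Andersen's theorem \cite[Ch.~XII]{Feller} states that the first $n$ partial sums are all positive with probability $4^{-n}\binom{2n}n$. This is the limit of $\P(N_0>n)$ as $R_0\to0$.
\end{proof}

\end{document}
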